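\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,enumitem,microtype}
\usepackage[top=3.5cm,bottom=3cm,left=3.25cm,right=3.25cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\Db}{D^b_{\operatorname{coh}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tf}{\mathrm{tf}}
\DeclareMathOperator{\Aut}{Aut}
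\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}

\title[Numerical isometries of Calabi--Yau threefolds]{Numerical isometries and Fourier--Mukai equivalences of Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
	We prove that every automorphism of the numerical Grothendieck group of a complex Calabi--Yau threefold which preserves the Euler form is induced by a composition of spherical twists and their inverses.
	There is no restriction on the Picard number or the fundamental group.
	The twists are taken along the structure sheaf and along line bundles on surfaces which are isolated in their Noether--Lefschetz loci.
	It follows that any two derived equivalent Calabi--Yau threefolds are related by a strongly filtered equivalence.
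	This gives a negative answer, in every dimension at least three, to the question of Lieblich and Olsson whether such an equivalence forces birationality.
	In fact, an equivalence between nonbirational Calabi--Yau threefolds can act on integral cohomology as an isomorphism of graded rings.
	By specialization, the answer is also negative in all sufficiently large characteristics.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Motivation}

Our subject is the following problem.

\begin{question}
	\label{q:main}
	Which isometries of numerical Grothendieck groups come from Fourier--Mukai equivalences, and what does such an isometry reveal about the underlying varieties?
\end{question}

Here is the setting.
A \textbf{Calabi--Yau threefold} is a smooth connected projective threefold $X$ with $\omega_X\cong\OO_X$ and $H^1(X,\OO_X)=0$.
The ground field is $\CC$ unless another one is named.
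The \textbf{numerical Grothendieck group} $N(X)$ is the quotient of $K_0(X)$ by the radical of the Euler form $\chi(E,F)=\sum_i(-1)^i\dim\Ext^i(E,F)$.
If $X$ has Picard number $\rho$, then $N(X)$ has rank $2\rho+2$, and $\chi$ is alternating and unimodular on it (Lemma~\ref{lem:lattice}).
Hence, there is a representation
\begin{equation}
	\label{eq:representation}
	\Aut\Db(X)\to\Sp(N(X))\cong\Sp_{2\rho+2}(\ZZ).
\end{equation}
The first half of Question~\ref{q:main} asks for its image.

For the second half, consider an equivalence $\Phi\colon\Db(X)\to\Db(Y)$ between smooth projective varieties.
Its action on cohomology usually mixes degrees.
One calls $\Phi$ \textbf{strongly filtered} if this action never lowers degrees, so that it preserves the codimension filtration (see Definition~\ref{def:filtered}).
Lieblich and Olsson studied this condition as a categorical replacement for the hypotheses of the classical Torelli theorems \cite{LO20}.

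\begin{question}[Lieblich--Olsson]
	\label{q:LO}
	Are two smooth projective varieties birational if they are related by a strongly filtered equivalence?
\end{question}

\subsection{Background}

Question~\ref{q:main} is well understood for K3 surfaces.
The autoequivalences of a complex projective K3 surface induce a subgroup of index two in the group of Hodge isometries of the Mukai lattice \cite{Orl97,HLOY04,HMS09}.
Moreover, K3 surfaces related by a filtered equivalence are isomorphic \cite{LO15}.
The autoequivalences of abelian varieties were determined by Orlov \cite{Orl02}, and Question~\ref{q:LO} has a positive answer in a number of further cases \cite{LO20}.

Much less is known for Calabi--Yau threefolds, cf.\ \cite[Problem 2.8]{Bri06}.
Szendr\H{o}i conjectured that diffeomorphisms of a mirror manifold are matched by Fourier--Mukai transforms, which suggests that the image of \eqref{eq:representation} is large \cite{Sze01}.
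Lunts used twists along line bundles to prove Zariski density results for this image \cite{Lun20}.
However, those twists can generate a subgroup of infinite index, as Brav and Thomas showed for the quintic \cite{BT14}.
To our knowledge, the image of \eqref{eq:representation} has not previously been determined for any Calabi--Yau threefold.
On the other side, derived equivalent Calabi--Yau threefolds need not be birational \cite{BC09}, even when they are deformation equivalent \cite{OR18,BCP20}.
These examples are therefore the natural test cases for Question~\ref{q:LO}.

The starting point for the present work was \cite{GLMP25}, which shows that the property of a given kernel to define an equivalence can be tested on fibers.
We ask instead which equivalences exist, and we use loc.\ cit.\ to carry the answer to other fields.

\subsection{Results}

\subsubsection{Autoequivalences}

The main result computes the image of \eqref{eq:representation} for all Calabi--Yau threefolds at once.

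\begin{theorem}
	\label{introthm:surjective}
	Let $X$ be a Calabi--Yau threefold.
	Then the subgroup of $\Aut\Db(X)$ generated by spherical twists surjects onto $\Sp(N(X))$.
	Moreover, every primitive element of $N(X)$ is the class of a spherical object.
\end{theorem}

See Theorem~\ref{thm:surjective}.
We do not assume that $X$ is general in moduli, that it is simply connected, or that it contains a rational curve.
Spherical twists act trivially on $H^3(X,\QQ)$.
Thus, the image of $\Aut\Db(X)$ in $\operatorname{GL}(H^\ast(X,\QQ))$ is the product of $\Sp(N(X))$ with a finite group of Hodge isometries of $H^3$.
See Corollary~\ref{cor:full_image}.
We do not determine this finite group in general, and we say nothing about the kernel of \eqref{eq:representation}.

\begin{example}
	Let $X\subseteq\PP^4$ be a smooth quintic.
	The twist along $\OO_X$ and the functor $-\otimes\OO_X(1)$ act on $N(X)$ through the monodromy group of the mirror quintic family.
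	This group is isomorphic to $\ZZ\ast\ZZ/5$, and has infinite index in $\Sp_4(\ZZ)$ \cite{BT14}.
	By Theorem~\ref{introthm:surjective}, the full group of autoequivalences acts through all of $\Sp_4(\ZZ)$.
	In particular, $\Db(X)$ contains a spherical object with the numerical class of a point.
\end{example}

\subsubsection{Filtered equivalences}

Theorem~\ref{introthm:surjective} implies that the action of an equivalence on $N(X)$ can be prescribed freely.

\begin{theorem}
	\label{introthm:filtered}
	Let $X$ and $Y$ be derived equivalent Calabi--Yau threefolds.
	Then every isometry $N(X)\to N(Y)$ is induced by an equivalence $\Db(X)\to\Db(Y)$.
	In particular, there is a strongly filtered equivalence between $X$ and $Y$.
\end{theorem}

See Theorem~\ref{thm:filtered}.
So, for Calabi--Yau threefolds, the hypothesis of Question~\ref{q:LO} is no stronger than derived equivalence.
Every pair of nonbirational Fourier--Mukai partners among them answers that question negatively.
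Strengthening the condition on cohomology does not help.

\begin{theorem}
	\label{introthm:ring}
	There exist simply connected Calabi--Yau threefolds $X$ and $Y$, which are deformation equivalent but not birational, and an equivalence $\Db(X)\to\Db(Y)$ whose action on cohomology restricts to an isomorphism of graded rings
	\begin{displaymath}
		H^\ast(X,\ZZ)\to H^\ast(Y,\ZZ)
	\end{displaymath}
	preserving Hodge structures, Chern classes, and ample classes.
\end{theorem}

See Theorem~\ref{thm:ring}.
The varieties are those of \cite{OR18,BCP20}, and what is new is the equivalence.
Taking products, we obtain negative answers to Question~\ref{q:LO} in every dimension $d\geq3$ and every Kodaira dimension $0,\dots,d-3$, as well as uniruled ones when $d\geq4$.
See Corollary~\ref{cor:products}.

\subsubsection{Other fields}

Theorems~\ref{introthm:surjective} and~\ref{introthm:filtered} have counterparts for the fibers of a suitable model over a finitely generated ring.
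See Proposition~\ref{prop:specialization}.
This has the following consequence.

\begin{corollary}
	\label{introcor:fields}
	There is an integer $p_0$ with the following property.
	Over every algebraically closed field of characteristic zero or greater than $p_0$, there exist nonbirational Calabi--Yau threefolds which are related by a strongly filtered equivalence.
\end{corollary}

See Corollary~\ref{cor:fields}.

\subsubsection{Methods}

A line bundle on a smooth ample surface $S\subseteq X$ is a spherical object of $\Db(X)$ as soon as its first Chern class does not remain of type $(1,1)$ under any first order deformation of $S$ in $X$.
Voisin proved that such isolated Noether--Lefschetz classes exist on every Calabi--Yau threefold, and used them to study Griffiths groups and the integral Hodge conjecture \cite{Voi92,Voi00,Voi06}.
Her theorem is the deep input for Theorem~\ref{introthm:surjective}.
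The link between Noether--Lefschetz loci and moduli of such sheaves is also familiar from Donaldson--Thomas theory, see e.g.\ \cite{FT21}.

Voisin's method only reaches the lattice points of an open cone in $H^2(S,\RR)$, over which one has no control.
Our key observation is that, along a line in a vanishing direction, the associated transvections commute and vary polynomially.
Finite differences then propagate them from the cone to the whole lattice.
See Lemma~\ref{lem:extrapolation} and Proposition~\ref{prop:all_transvections}.
What remains is a generation argument in the spirit of \cite{Jan83,Bea86}.
The groups in those works often preserve a quadratic form modulo two.
Here, this is ruled out by using a surface whose class is divisible by two.

\section{Preliminaries}
\label{sec:prelim}

Functors between derived categories are exact and linear over the ground field.
For an abelian group $A$, we write $A_\tf$ for its quotient by torsion.

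\subsection{Integral transforms}

Let $X$ and $Y$ be smooth projective varieties.
Every equivalence $\Phi\colon\Db(X)\to\Db(Y)$ is the integral transform $\Phi_P$ for some $P\in\Db(X\times Y)$, which is unique up to isomorphism \cite{Orl97}.
The \textbf{Mukai vector} of $E\in\Db(X)$ is $\nu(E):=\ch(E)\sqrt{\td(X)}$.
The correspondence $\nu(P)$ defines a bijection $\Phi^H\colon H^\ast(X,\QQ)\to H^\ast(Y,\QQ)$.
It preserves the parity of degrees and the Mukai pairing, is compatible with composition, and satisfies $\Phi^H(\nu(E))=\nu(\Phi(E))$.
See \cite[\S 5.2]{Huy06}.
We denote by $\Phi^N\colon N(X)\to N(Y)$ the isometry induced by $\Phi$.

If $X$ is a Calabi--Yau threefold, then $H^2(X,\OO_X)=0$ by Serre duality.
Hence, $\operatorname{Pic}(X)=H^2(X,\ZZ)$, all even cohomology classes are of Hodge type $(i,i)$, and the odd rational cohomology is concentrated in degree three.

\begin{lemma}
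	\label{lem:partner}
	Let $X$ be a Calabi--Yau threefold, $Y$ a smooth projective variety, and $\Phi\colon\Db(X)\to\Db(Y)$ an equivalence.
	Then $Y$ is a Calabi--Yau threefold, and $\Phi^H$ restricts to an isomorphism of Hodge structures $H^3(X,\ZZ)_\tf\to H^3(Y,\ZZ)_\tf$ preserving the intersection form.
\end{lemma}

\begin{proof}
	The dimension and the triviality of the canonical bundle are derived invariants \cite[Proposition 4.1]{Huy06}, and so is $h^1(\OO)$ \cite{PS11}.
	The second claim is \cite[Proposition 2.1 and its proof]{OR18}, where it is credited to Addington.
\end{proof}

\subsection{The numerical lattice}

Let $X$ be a Calabi--Yau threefold.
By the hard Lefschetz theorem, $H^{\mathrm{even}}(X,\QQ)$ is generated as an algebra by divisor classes.
It is therefore spanned by Chern characters of line bundles.
The Riemann--Roch formula
\begin{displaymath}
	\chi(E,F)=\int_X\ch(E)^\vee\ch(F)\td(X)
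\end{displaymath}
now shows that the radical of $\chi$ is the kernel of $\ch$.
We use $\ch$ to regard $N(X)$ as a lattice in $H^{\mathrm{even}}(X,\QQ)$, and write $\ch_i(x)$ for the component of $x$ in degree $2i$.
Set
\begin{displaymath}
	F^iN(X):=\{x\in N(X):\ch_j(x)=0\textrm{ for all }j<i\}.
\end{displaymath}
Let $e\in N(X)$ be the class of $\OO_X$, and let $p\in N(X)$ be the class of a closed point.
Then $\chi(e,p)=1$ and $p^\perp=F^1N(X)$.

\begin{lemma}
	\label{lem:lattice}
	Let $X$ be a Calabi--Yau threefold.
	\begin{enumerate}
		\item \label{lem:lattice1} For $0\leq i\leq3$, the map $\ch_i$ induces an isomorphism
		\begin{displaymath}
			F^iN(X)/F^{i+1}N(X)\to H^{2i}(X,\ZZ)_\tf.
		\end{displaymath}
		\item \label{lem:lattice2} $N(X)$ is the image of topological $K$-theory $K^0_{\mathrm{top}}(X)$ under $\ch$.
		\item \label{lem:lattice3} The form $\chi$ on $N(X)$ is alternating and unimodular, and $F^2N(X)$ is a primitive Lagrangian sublattice.
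	\end{enumerate}
\end{lemma}

\begin{proof}
	Suppose $x\in K^0_{\mathrm{top}}(X)$ satisfies $\ch_j(x)=0$ for $j<i$.
	Then $\ch_i(x)$ is an integral class.
	Indeed, for $i=0,1,2$ it equals the rank, $c_1(x)$, and $-c_2(x)$, respectively.
	For $i=3$, its degree is $\int_X\ch(x)\td(X)$, which is an integer \cite{AH59}.
	Conversely, every integral class of degree $2i$ arises in this way from an element of $K_0(X)$.
	For $i=0,1,3$, use $\OO_X$, the differences $[L]-[\OO_X]$ with $L$ a line bundle, and a point.
	For $i=2$, use structure sheaves of curves, whose classes generate $H^4(X,\ZZ)$ by \cite[Theorem 2]{Voi06}.
	This proves \eqref{lem:lattice1} and \eqref{lem:lattice2}.

	Serre duality shows that $\chi$ is alternating.
	If $x\in F^iN(X)$ and $y\in F^jN(X)$, then $\chi(x,y)$ vanishes when $i+j>3$, and it equals $(-1)^i\int_X\ch_i(x)\ch_j(y)$ when $i+j=3$.
	Thus, \eqref{lem:lattice3} follows from \eqref{lem:lattice1} and Poincar\'e duality.
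\end{proof}

\subsection{Spherical twists}

Let $X$ be a Calabi--Yau threefold.
An object $E\in\Db(X)$ is \textbf{spherical} if $\Ext^i(E,E)$ has dimension one for $i=0,3$ and vanishes otherwise.
For instance, $\OO_X$ is spherical.
Such an object gives an autoequivalence $T_E$, called the \textbf{spherical twist} along $E$ \cite{ST01}.
It acts trivially on odd cohomology, and acts on $N(X)$ by
\begin{equation}
	\label{eq:twist}
	x\mapsto x-\chi([E],x)[E].
\end{equation}
See \cite[Proposition 8.6 and Lemma 8.12]{Huy06}.
We denote by $\Gamma_X\subseteq\Sp(N(X))$ the subgroup generated by the maps \eqref{eq:twist} for all spherical $E$.

\subsection{Filtered equivalences}

\begin{definition}
	\label{def:filtered}
	An equivalence $\Phi_P$ between smooth projective varieties $X$ and $Y$ of dimension $d$ is \textbf{strongly filtered} if the class $\ch_j(P)\in H^{2j}(X\times Y,\QQ)$ vanishes for all $j<d$.
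	Over an algebraically closed field of characteristic zero or greater than $2d+1$, we require this vanishing in $\ell$-adic, de Rham, and Hodge cohomology, and also in rational crystalline cohomology if the characteristic is positive.
\end{definition}

\begin{lemma}
	\label{lem:filtered}
	An equivalence $\Phi$ is strongly filtered if, and only if, $\Phi^H$ maps $H^k(X,\QQ)$ into $\bigoplus_{l\geq k}H^l(Y,\QQ)$ for every $k$.
	For Calabi--Yau threefolds, this holds if, and only if, $\Phi^N(F^iN(X))\subseteq F^iN(Y)$ for every $i$.
\end{lemma}

\begin{proof}
	Write $\Phi=\Phi_P$.
	Since $\sqrt{\td}$ has constant term one, $\ch(P)$ vanishes in degrees below $2d$ exactly when $\nu(P)$ does.
	The component of $\nu(P)$ in degree $2j$ shifts cohomological degrees by $2j-2d$.
	By the K\"unneth formula and Poincar\'e duality, it vanishes exactly when it acts by zero.
	This gives the first claim.
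	For a Calabi--Yau threefold, the odd cohomology lies in a single degree, and the Mukai vectors of the elements of $F^iN(X)$ span $\bigoplus_{j\geq i}H^{2j}(X,\QQ)$.
	The second claim follows.
\end{proof}

\begin{remark}
	In \cite{LO20}, the condition is phrased by asking that realizations of $\Phi$ preserve the codimension filtration.
	We have stated it on the kernel so as to treat these realizations together.
	The proof of Lemma~\ref{lem:filtered} applies to each cohomology theory in Definition~\ref{def:filtered}.
	Homologically trivial correspondences act by zero on numerical Chow groups, so the filtration on those groups is preserved too.
	Over $\CC$, the action on Hochschild homology is identified with $\Phi^H$ \cite[Theorem 1.2]{MS09}.
	For a Calabi--Yau threefold, the same then holds for Hochschild cohomology.
	Indeed, contraction with a volume form identifies it with Hochschild homology, compatibly with the Hochschild--Kostant--Rosenberg filtrations \cite{CRV12}, and $\Phi^H$ preserves the line spanned by a volume form.
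\end{remark}

\section{Transvections}
\label{sec:transvections}

\begin{setup}
	\label{setup:lattice}
	Let $\Lambda$ be a free abelian group of finite rank with a unimodular alternating form $\langle-,-\rangle$.
	Fix $e,p\in\Lambda$ with $\langle e,p\rangle=1$, and set $M:=\{e,p\}^\perp$.
	Thus, $M$ is unimodular, $\Lambda=\ZZ e\oplus\ZZ p\oplus M$, and $p^\perp=\ZZ p\oplus M$.
	For $v\in\Lambda$ and $w\in p^\perp$, define
	\begin{displaymath}
		\tau_v(x):=x-\langle v,x\rangle v,
		\qquad
		\varepsilon_w(x):=x-\langle w,x\rangle p-\langle p,x\rangle w.
	\end{displaymath}
	The map $\tau_v\in\Sp(\Lambda)$ is the \textbf{transvection} along $v$.
	It satisfies $\tau_{mv}=\tau_v^{m^2}$ for $m\in\ZZ$, and $g\tau_vg^{-1}=\tau_{g(v)}$ for $g\in\Sp(\Lambda)$.
\end{setup}

\begin{lemma}
	\label{lem:identities}
	In Setup~\ref{setup:lattice}, let $v,w\in p^\perp$ and $k\in\ZZ$.
	Then $\tau_v$, $\varepsilon_v$, and $\tau_p$ are pairwise commuting elements of $\Sp(\Lambda)$, and
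	\begin{align}
		\tau_{v+kp}&=\tau_v\,\varepsilon_v^k\,\tau_p^{k^2},\label{eq:quadratic}\\
		\varepsilon_v\,\varepsilon_w&=\varepsilon_{v+w}\,\tau_p^{-\langle v,w\rangle}.\label{eq:heisenberg}
	\end{align}
\end{lemma}

\begin{proof}
	The endomorphisms $\tau_v-1$, $\varepsilon_v-1$, and $\tau_p-1$ take values in $\ZZ v+\ZZ p$ and vanish on this subgroup.
	So, the product of any two of them is zero.
	It follows that the three maps commute, and that \eqref{eq:quadratic} amounts to the expansion
	\begin{displaymath}
		\tau_{v+kp}(x)=x-\langle v,x\rangle v-k\big(\langle v,x\rangle p+\langle p,x\rangle v\big)-k^2\langle p,x\rangle p.
	\end{displaymath}
	Taking $k=1$ shows that $\varepsilon_v$ is symplectic.
	Finally, $\langle p,\varepsilon_w(x)\rangle=\langle p,x\rangle$ and $\langle v,\varepsilon_w(x)\rangle=\langle v,x\rangle-\langle v,w\rangle\langle p,x\rangle$.
	Therefore, $\varepsilon_v\varepsilon_w(x)=\varepsilon_{v+w}(x)+\langle v,w\rangle\langle p,x\rangle p$, which is \eqref{eq:heisenberg}.
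\end{proof}

\begin{lemma}
	\label{lem:extrapolation}
	In Setup~\ref{setup:lattice}, let $\Gamma\subseteq\Sp(\Lambda)$ be a subgroup and $v\in p^\perp$.
	Let $k\colon\ZZ\to\ZZ$ be given by a polynomial of degree at most two with rational coefficients.
	If $\tau_{v+k(t)p}\in\Gamma$ for all $t\gg0$, then $\tau_{v+k(t)p}\in\Gamma$ for all $t\in\ZZ$.
\end{lemma}

\begin{proof}
	By Lemma~\ref{lem:identities}, the map $(a,b,c)\mapsto\tau_v^a\varepsilon_v^b\tau_p^c$ is a homomorphism $\ZZ^3\to\Sp(\Lambda)$.
	It sends $(1,k(t),k(t)^2)$ to $g(t):=\tau_{v+k(t)p}$.
	This vector is a polynomial in $t$ of degree at most four, so its fifth finite difference vanishes.
	Hence,
	\begin{displaymath}
		g(t)=g(t+1)^{5}\,g(t+2)^{-10}\,g(t+3)^{10}\,g(t+4)^{-5}\,g(t+5).
	\end{displaymath}
	Now use descending induction on $t$.
\end{proof}

The next lemma is classical, and its short proof is included so that the argument can be checked in one place.

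\begin{lemma}
	\label{lem:generation}
	In Setup~\ref{setup:lattice}, let $\Gamma\subseteq\Sp(\Lambda)$ be a subgroup containing $\tau_e$, $\tau_p$, and $\varepsilon_w$ for all $w\in M$.
	Then $\Gamma$ acts transitively on primitive vectors, and $\Gamma=\Sp(\Lambda)$.
\end{lemma}

\begin{proof}
	We have $\tau_e(p)=p-e$ and $\tau_p(e)=e+p$.
	So, $\tau_e$ and $\tau_p$ generate $\operatorname{SL}_2(\ZZ)$, acting on $\ZZ e\oplus\ZZ p$ and fixing $M$ pointwise.

	Let $x$ be primitive.
	After applying an element of $\operatorname{SL}_2(\ZZ)$, we have $x=ae+m$ with $m\in M$.
	Let $b\geq0$ generate the ideal $\langle M,m\rangle\subseteq\ZZ$, and pick $w\in M$ with $\langle w,m\rangle=b$.
	Since $M$ is unimodular, $m\in bM$, and so $a$ and $b$ are coprime.
	Now $\varepsilon_w(x)=ae-bp+(m+aw)$.
	An element of $\operatorname{SL}_2(\ZZ)$ takes this vector to $e+m'$ with $m'\in M$, and $\varepsilon_{-m'}(e+m')=e$.
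	This proves transitivity.
	Conjugating $\tau_e$ and taking powers, we see that $\Gamma$ contains every transvection.

	For the equality, we induct on the rank of $\Lambda$.
	Let $g\in\Sp(\Lambda)$.
	By transitivity, we may multiply $g$ by an element of $\Gamma$ and assume $g(p)=p$.
	Then $g(e)=e+cp+m$ with $c\in\ZZ$ and $m\in M$.
	This vector equals $\tau_p^c\varepsilon_m(e)$, and $\tau_p^c\varepsilon_m$ fixes $p$.
	Thus, we may also assume $g(e)=e$, i.e.\ $g\in\Sp(M)$.
	If $M=0$, we are done.
	Otherwise, $\Gamma\cap\Sp(M)$ contains all transvections of $M$.
	By \eqref{eq:quadratic}, it satisfies the hypothesis of the lemma for $M$, and so it equals $\Sp(M)$ by induction.
\end{proof}

\begin{proposition}
	\label{prop:criterion}
	In Setup~\ref{setup:lattice}, let $\Gamma\subseteq\Sp(\Lambda)$ be a subgroup containing $\tau_e$.
	Set
	\begin{displaymath}
		\Sigma:=\{v\in p^\perp:\tau_{v+kp}\in\Gamma\textrm{ for all }k\in\ZZ\}.
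	\end{displaymath}
	Suppose $\Sigma$ generates $p^\perp$ and contains $2w_0$ for some $w_0\in p^\perp$.
	Then $\Gamma=\Sp(\Lambda)$.
\end{proposition}

\begin{proof}
	Let $v\in\Sigma$.
	By \eqref{eq:quadratic}, the group $\Gamma$ contains
	\begin{equation}
		\label{eq:two_elements}
		\tau_{v+p}\,\tau_v^{-1}=\varepsilon_v\tau_p
		\qquad\textrm{and}\qquad
		\tau_{v+p}\,\tau_{v-p}\,\tau_v^{-2}=\tau_p^2.
	\end{equation}
	Consider the set $W$ of those $w\in p^\perp$ for which $\varepsilon_w\tau_p^a\in\Gamma$ for some $a\in\ZZ$.
	It is a subgroup by \eqref{eq:heisenberg}, and it contains $\Sigma$ by \eqref{eq:two_elements}.
	Hence, $W=p^\perp$.

	Pick $a$ with $\varepsilon_{w_0}\tau_p^a\in\Gamma$.
	The square of this element is $\varepsilon_{2w_0}\tau_p^{2a}$, and $\tau_p^2\in\Gamma$, so $\varepsilon_{2w_0}\in\Gamma$.
	On the other hand, $2w_0\in\Sigma$ gives $\varepsilon_{2w_0}\tau_p\in\Gamma$.
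	Therefore, $\tau_p\in\Gamma$.
	As $W=p^\perp$, it follows that $\varepsilon_w\in\Gamma$ for all $w\in p^\perp$, and Lemma~\ref{lem:generation} applies.
\end{proof}

\section{Spherical sheaves on ample surfaces}
\label{sec:surfaces}

From now on, Setup~\ref{setup:lattice} is applied to $\Lambda=N(X)$ with the form $\chi$ and the classes $e$ and $p$ of \S\ref{sec:prelim}.
By \eqref{eq:twist}, the twist along a spherical object $E$ acts by $\tau_{[E]}$.

\begin{setup}
	\label{setup:surface}
	Let $X$ be a Calabi--Yau threefold of Picard number $\rho$, let $D$ be an ample divisor, and let $i\colon S\to X$ be the inclusion of a smooth member of $|D|$.
	Set
	\begin{displaymath}
		\Lambda_S:=H^2(S,\ZZ)_\tf,
		\qquad
		V:=\ker\big(i_\ast\colon\Lambda_S\to H^4(X,\ZZ)_\tf\big).
	\end{displaymath}
	For $\lambda\in\Lambda_S$, define an element of $H^{\mathrm{even}}(X,\QQ)$ by
	\begin{equation}
		\label{eq:class}
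		c(\lambda):=D+\Big(i_\ast\lambda-\frac{D^2}{2}\Big)+\Big(\frac{\lambda^2-\lambda\cdot i^\ast D}{2}+\frac{D^3}{6}\Big)p.
	\end{equation}
	For $\lambda\in H^1(S,\Omega_S)$, denote by
	\begin{displaymath}
		\mu_\lambda\colon H^0(S,N_{S/X})\to H^2(S,\OO_S)
	\end{displaymath}
	the Kodaira--Spencer map $H^0(S,N_{S/X})\to H^1(S,T_S)$ followed by contraction with $\lambda$.
\end{setup}

We record some standard facts about Setup~\ref{setup:surface}.
Adjunction gives $N_{S/X}\cong\OO_S(D)\cong\omega_S$, so the source and target of $\mu_\lambda$ have the same dimension.
Kodaira vanishing gives $H^1(S,\OO_S)=0$.
The map $i_\ast$ above is surjective by the Lefschetz hyperplane theorem.
If $L$ is a line bundle on $S$, then $\ch(i_\ast L)=c(c_1(L))$ by Grothendieck--Riemann--Roch.
Finally, Wu's formula says that
\begin{equation}
	\label{eq:wu}
	\lambda^2\equiv\lambda\cdot i^\ast D\pmod 2
	\qquad\textrm{for all }\lambda\in\Lambda_S.
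\end{equation}
By the projection formula, $V$ is the orthogonal complement of $i^\ast H^2(X,\ZZ)$.
Thus, $V$ is an even lattice, and
\begin{equation}
	\label{eq:translate}
	c(\lambda+\delta)=c(\lambda)+\Big(\lambda\cdot\delta+\frac{\delta^2}{2}\Big)p
	\qquad\textrm{for }\lambda\in\Lambda_S\textrm{ and }\delta\in V.
\end{equation}

\subsection{Rigidity}

\begin{lemma}
	\label{lem:spherical}
	In Setup~\ref{setup:surface}, let $L$ be a line bundle on $S$ for which $\mu_{c_1(L)}$ is injective.
	Then $i_\ast L$ is a spherical object of $\Db(X)$.
\end{lemma}

\begin{proof}
	Set $E:=i_\ast L$.
	Since $S$ is connected, $\operatorname{Hom}(E,E)=\CC$.
	By Serre duality, it is enough to prove $\Ext^1(E,E)=0$, i.e.\ that every flat deformation $\widetilde{E}$ of $E$ over $A:=\CC[\epsilon]/(\epsilon^2)$ is trivial.

	The sheaf $E$ is locally generated by one element, and hence so is $\widetilde{E}$.
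	Let $\widetilde{S}\subseteq X\times\Spec(A)$ be the subscheme defined by the annihilator of $\widetilde{E}$.
	Then $\widetilde{E}$ is locally isomorphic to $\OO_{\widetilde{S}}$.
	So, $\widetilde{S}$ is a flat deformation of $S$ in $X$, and $\widetilde{E}$ is a line bundle on it which extends $L$.
	Let $s\in H^0(S,N_{S/X})$ be the class of $\widetilde{S}$.
	Up to a nonzero constant, the obstruction to extending $L$ to $\widetilde{S}$ is $\mu_{c_1(L)}(s)$ \cite[Theorem 3.3.11]{Ser06}.
	This obstruction vanishes, which forces $s=0$ and $\widetilde{S}=S\times\Spec(A)$.
	The extensions of $L$ to $S\times\Spec(A)$ are classified by $H^1(S,\OO_S)=0$, so $\widetilde{E}$ is trivial.
\end{proof}

The following is the Calabi--Yau case of \cite[Proposition 2]{Voi06}, see also \cite{Voi92}.

\begin{theorem}[Voisin]
	\label{thm:voisin}
	Let $X$ be a Calabi--Yau threefold and $H$ a very ample divisor on $X$.
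	For every sufficiently large integer $n$ and for general $S\in|nH|$, there exists $\lambda\in H^1(S,\Omega_S)$ such that $\mu_\lambda$ is surjective.
\end{theorem}

The passage from one such class to a cone of them is Green's argument for the density of Noether--Lefschetz loci, as used in \cite[\S 1]{Voi06}.
We repeat it because we need the zeros to remain nondegenerate and the cone to meet $V$.

\begin{proposition}
	\label{prop:cone}
	In Setup~\ref{setup:surface}, assume that $\mu_{\lambda}$ is surjective for some $\lambda\in H^1(S,\Omega_S)$.
	Then there is an open subset $\mathcal{C}\subseteq H^2(S,\RR)$, stable under multiplication by positive scalars, such that:
	\begin{enumerate}
		\item \label{prop:cone1} $\mathcal{C}\cap V$ is nonempty
		\item \label{prop:cone2} for every $\lambda\in\mathcal{C}\cap\Lambda_S$, the element $c(\lambda)$ is the class of a spherical sheaf on $X$.
	\end{enumerate}
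\end{proposition}

\begin{proof}
	The map $\mu_\lambda$ is linear in $\lambda$, and its source and target have equal dimension.
	So, it is bijective for $\lambda$ in a nonempty Zariski open subset of $H^{1,1}(S)$.
	Such a subset contains a real class $\lambda_0$.
	By the Hodge index theorem, $H^2(S,\RR)=i^\ast H^2(X,\RR)\oplus V_\RR$.
	The first summand is spanned by classes of line bundles on $X$.
	These extend to every deformation of $S$ in $X$, so $\mu_\lambda=0$ for $\lambda$ in this summand.
	After projecting, we may therefore assume $\lambda_0\in V_\RR\cap H^{1,1}(S)$.

	Let $B\subseteq|D|$ be a small ball centered at the point $0$ corresponding to $S$, which parametrizes smooth surfaces $S_b$.
	Since $H^1(X,\OO_X)=0$, its tangent space at $b$ is $H^0(S_b,N_{S_b/X})$.
	Identify $H^2(S_b,\ZZ)$ with $H^2(S,\ZZ)$ by parallel transport.
	This identification respects the intersection forms and the Gysin maps to $H^4(X,\ZZ)$.

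	Let $\mathcal{H}$ be the holomorphic vector bundle on $B$ with fibers $H^2(S_b,\OO_{S_b})$.
	It is a quotient of the constant bundle with fiber $H^2(S,\CC)$.
	Hence, each $\lambda\in H^2(S,\RR)$ gives a holomorphic section $\sigma_\lambda$ of $\mathcal{H}$, which depends linearly on $\lambda$.
	As $\lambda$ is real, $\sigma_\lambda(b)=0$ exactly when $\lambda$ has type $(1,1)$ on $S_b$.
	At such a zero, the derivative of $\sigma_\lambda$ is, up to sign, the map $\mu_\lambda$ for the surface $S_b$ \cite[\S 5.3]{Voi03}.
	In particular, $\sigma_{\lambda_0}$ vanishes at $0$ with invertible derivative.
	By the implicit function theorem, there is an open neighborhood $U\subseteq H^2(S,\RR)$ of $\lambda_0$ such that, for every $\lambda\in U$, the section $\sigma_\lambda$ vanishes with invertible derivative at some point of $B$.
	By linearity, the same is true for every $\lambda\in\mathcal{C}:=\RR_{>0}\cdot U$.

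	The set $\mathcal{C}\cap V_\RR$ is open in $V_\RR$ and contains $\lambda_0$.
	It thus contains a rational point, and then an integral one.
	This gives \eqref{prop:cone1}.
	For \eqref{prop:cone2}, let $\lambda\in\mathcal{C}\cap\Lambda_S$, and let $b$ be a zero of $\sigma_\lambda$ with invertible derivative.
	By the Lefschetz theorem on $(1,1)$-classes, $\lambda$ is the class of a line bundle $L$ on $S_b$.
	The pushforward of $L$ to $X$ has Chern character $c(\lambda)$, and it is spherical by Lemma~\ref{lem:spherical}.
\end{proof}

\subsection{Numerical classes}

\begin{lemma}
	\label{lem:hyperbolic}
	Let $H$ be an ample divisor on $X$, and consider Setup~\ref{setup:surface} with $D=nH$.
	If $n$ is sufficiently large, then there exist $\delta_1,\delta_2\in V$ with $\delta_1^2=\delta_2^2=0$ and $\delta_1\cdot\delta_2=1$.
\end{lemma}

\begin{proof}
	We use the following result of Nikulin \cite[Corollary 1.13.5]{Nik79}.
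	An even nondegenerate indefinite lattice has a hyperbolic plane as an orthogonal summand, provided that its rank is at least $l+3$, where $l$ is the minimal number of generators of its discriminant group.

	The map $i^\ast\colon H^2(X,\ZZ)_\tf\to\Lambda_S$ is the transpose of the surjection $i_\ast$, and so it is a primitive embedding.
	Its image has signature $(1,\rho-1)$ by the Hodge index theorem.
	Since $\Lambda_S$ is unimodular, this image and its complement $V$ have isomorphic discriminant groups.
	Hence, $l\leq\rho$ for $V$, and $V$ has signature $(2h^{2,0}(S),\,h^{1,1}(S)-\rho)$.
	Moreover, $b_1(S)=0$ and
	\begin{displaymath}
		\chi(\OO_S)=\frac{D^3}{6}+\frac{c_2(X)\cdot D}{12},
		\qquad
		c_2(S)=D^3+c_2(X)\cdot D.
	\end{displaymath}
	So, $h^{2,0}(S)$ and $h^{1,1}(S)$ are asymptotic to $\frac{1}{6}n^3H^3$ and $\frac{2}{3}n^3H^3$, respectively.
	Nikulin's theorem thus applies to $V$ when $n$ is large.
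\end{proof}

\begin{lemma}
	\label{lem:all_classes}
	In Setup~\ref{setup:surface}, assume there are $\delta_1,\delta_2\in V$ as in Lemma~\ref{lem:hyperbolic}.
	Then every $x\in F^1N(X)$ with $\ch_1(x)=D$ equals $c(\lambda)$ for some $\lambda\in\Lambda_S$.
\end{lemma}

\begin{proof}
	The element $x-[\OO_S]=x-c(0)$ lies in $F^2N(X)$, so its component in degree four is integral by Lemma~\ref{lem:lattice}.
	Write this component as $i_\ast\lambda$ with $\lambda\in\Lambda_S$.
	Then $x=c(\lambda)+mp$ for some $m\in\QQ$.
	Multiplying by $\td(X)$ and integrating gives
	\begin{displaymath}
		m=\chi(e,x)-\chi(\OO_S)-\frac{\lambda^2-\lambda\cdot i^\ast D}{2},
	\end{displaymath}
	which is an integer by \eqref{eq:wu}.
	For $\delta=a\delta_1+b\delta_2$, we have
	\begin{displaymath}
		\lambda\cdot\delta+\frac{\delta^2}{2}=(a+\lambda\cdot\delta_2)(b+\lambda\cdot\delta_1)-(\lambda\cdot\delta_1)(\lambda\cdot\delta_2).
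	\end{displaymath}
	Take $a=1-\lambda\cdot\delta_2$.
	The right-hand side then takes every integer value as $b$ varies.
	When it equals $m$, we obtain $x=c(\lambda+\delta)$ from \eqref{eq:translate}.
\end{proof}

\begin{proposition}
	\label{prop:all_transvections}
	Let $X$ be a Calabi--Yau threefold and $H$ a very ample divisor on $X$.
	There is an integer $n_H$ such that $\tau_x\in\Gamma_X$ whenever $x\in F^1N(X)$ satisfies $\ch_1(x)=nH$ for some $n\geq n_H$.
\end{proposition}

\begin{proof}
	Choose $n_H$ so that Theorem~\ref{thm:voisin} and Lemma~\ref{lem:hyperbolic} apply for all $n\geq n_H$.
	Let $x$ and $n$ be as in the statement, and let $S\in|nH|$ be general.
	By Lemma~\ref{lem:all_classes}, $x=c(\lambda)$ for some $\lambda\in\Lambda_S$.
	Let $\mathcal{C}$ be the cone of Proposition~\ref{prop:cone}, and pick $\delta\in\mathcal{C}\cap V$.
	For $t\in\ZZ$, formula \eqref{eq:translate} reads
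	\begin{displaymath}
		c(\lambda+t\delta)=x+k(t)p,
		\qquad
		k(t):=(\lambda\cdot\delta)\,t+\frac{\delta^2}{2}\,t^2\in\ZZ.
	\end{displaymath}
	As $\mathcal{C}$ is an open cone containing $\delta$, it contains $\lambda+t\delta=t(\delta+t^{-1}\lambda)$ for all $t\gg0$.
	For these $t$, the element $x+k(t)p$ is the class of a spherical sheaf, and so $\tau_{x+k(t)p}\in\Gamma_X$.
	By Lemma~\ref{lem:extrapolation}, this membership persists at $t=0$, where $k(0)=0$.
\end{proof}

\section{Autoequivalences \& filtered equivalences}
\label{sec:main}

\begin{theorem}
	\label{thm:surjective}
	Let $X$ be a Calabi--Yau threefold.
	Then $\Gamma_X=\Sp(N(X))$, and every primitive element of $N(X)$ is the class of a spherical object of $\Db(X)$.
\end{theorem}

\begin{proof}
	We verify the hypotheses of Proposition~\ref{prop:criterion} for $\Gamma_X$.
	As $\OO_X$ is spherical, $\tau_e\in\Gamma_X$.
	Let $H$ be very ample and $n\geq n_H$.
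	Adding a multiple of $p$ to a class changes neither $\ch_0$ nor $\ch_1$.
	So, by Proposition~\ref{prop:all_transvections}, the set $\Sigma$ contains every $x\in F^1N(X)$ with $\ch_1(x)=nH$.

	These elements form a nonempty coset of $F^2N(X)$, and hence the subgroup generated by $\Sigma$ contains $F^2N(X)$.
	Comparing $n$ with $n+1$, it also contains an element with $\ch_1=H$.
	Very ample classes generate $H^2(X,\ZZ)_\tf$.
	By Lemma~\ref{lem:lattice}, $\Sigma$ therefore generates $F^1N(X)=p^\perp$.
	Lastly, set $w_0:=[\OO_X(nH)]-[\OO_X]\in p^\perp$.
	Then $\ch_1(2w_0)=2nH$, so $2w_0\in\Sigma$.
	We conclude that $\Gamma_X=\Sp(N(X))$.

	Let $v\in N(X)$ be primitive.
	By Lemma~\ref{lem:generation}, $v=g(e)$ for some $g\in\Sp(N(X))$.
	If $\Psi$ is an autoequivalence with $\Psi^N=g$, then $\Psi(\OO_X)$ is a spherical object of class $v$.
\end{proof}

\begin{corollary}
	\label{cor:full_image}
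	Let $X$ be a Calabi--Yau threefold, and let $G_X$ be the group of Hodge isometries of $H^3(X,\ZZ)_\tf$.
	Then $G_X$ is finite, and the image of $\Aut\Db(X)$ in $\operatorname{GL}(H^\ast(X,\QQ))$ is $\Sp(N(X))\times G$ for a subgroup $G\subseteq G_X$ containing $-1$.
	Here $\Sp(N(X))$ acts on even cohomology through Mukai vectors.
\end{corollary}

\begin{proof}
	Since $H^5(X,\QQ)=0$, all of $H^3(X,\QQ)$ is primitive, and the intersection form is a polarization.
	Thus, $G_X$ preserves a lattice and a definite quadratic form, so it is finite.
	By Lemma~\ref{lem:partner}, the image lies in $\Sp(N(X))\times G_X$.
	It contains $\Sp(N(X))\times\{1\}$ by Theorem~\ref{thm:surjective}, because spherical twists act trivially on odd cohomology.
	It also contains $(-1,-1)$, which is the action of the shift.
\end{proof}

In particular, if $G_X=\{\pm1\}$, then every element of $\Sp(N(X))\times G_X$ is induced by an autoequivalence.

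\begin{theorem}
	\label{thm:filtered}
	Let $\Phi_0\colon\Db(X)\to\Db(Y)$ be an equivalence between Calabi--Yau threefolds.
	\begin{enumerate}
		\item \label{thm:filtered1} For every isometry $\psi\colon N(X)\to N(Y)$, there is an equivalence $\Phi$ such that $\Phi^N=\psi$ and $\Phi^H$ agrees with $\Phi_0^H$ on $H^3(X,\QQ)$.
		\item \label{thm:filtered2} There is a strongly filtered equivalence $\Phi\colon\Db(X)\to\Db(Y)$ for which $\Phi^N$ preserves the classes of a point and of the structure sheaf.
	\end{enumerate}
\end{theorem}

\begin{proof}
	By Theorem~\ref{thm:surjective}, some composition $\Psi$ of spherical twists and their inverses satisfies $\Psi^N=(\Phi_0^N)^{-1}\circ\psi$.
	Then $\Phi:=\Phi_0\circ\Psi$ proves \eqref{thm:filtered1}.

	For \eqref{thm:filtered2}, write $N(X)=\ZZ e\oplus\ZZ p\oplus M$ as in Setup~\ref{setup:lattice}.
	We have
	\begin{displaymath}
		F^3N(X)=\ZZ p,
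		\qquad
		F^2N(X)=\ZZ p\oplus M',
		\qquad
		F^1N(X)=\ZZ p\oplus M,
	\end{displaymath}
	where $M':=M\cap F^2N(X)$ is a primitive Lagrangian sublattice of $M$ by Lemma~\ref{lem:lattice}.
	A basis of $M'$ extends to a symplectic basis of $M$.
	Choose a basis of the same kind for $N(Y)$.
	The two lattices have the same rank because $\Phi_0^N$ is bijective.
	Matching the bases gives an isometry $\psi$ which preserves $e$, $p$, and the filtrations.
	Now apply \eqref{thm:filtered1} and Lemma~\ref{lem:filtered}.
\end{proof}

\section{Failure of birationality}
\label{sec:birationality}

\begin{setup}
	\label{setup:grassmannians}
	Consider the Pl\"ucker embedding $\Gr(2,5)\subseteq\PP^9$.
	For $g\in\operatorname{PGL}_{10}(\CC)$, set $X_g:=\Gr(2,5)\cap g\Gr(2,5)$.
	Fix a general $g$, denote by $g^{-t}$ its inverse transpose, and set $X:=X_g$ and $Y:=X_{g^{-t}}$.
	We use the following known facts.
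	\begin{itemize}
		\item $X$ and $Y$ are simply connected Calabi--Yau threefolds, their Picard groups are generated by the hyperplane class, and $H^3(-,\ZZ)$ is torsion free for both \cite[\S 1 and Lemma 3.3]{OR18}.
		\item $X$ and $Y$ are derived equivalent \cite[Proposition 1.1]{OR18}, see also \cite{JLX21,KP21}.
		\item $X$ and $Y$ are not birational \cite[Theorem 4.1]{OR18}, see also \cite{BCP20}.
	\end{itemize}
	By the first item and Poincar\'e duality, $X$ and $Y$ have torsion free integral cohomology, which vanishes in degrees one and five.
\end{setup}

\begin{theorem}
	\label{thm:ring}
	In Setup~\ref{setup:grassmannians}, $X$ and $Y$ are deformation equivalent, and there is an equivalence $\Phi\colon\Db(X)\to\Db(Y)$ such that $\Phi^H$ restricts to an isomorphism of graded rings $H^\ast(X,\ZZ)\to H^\ast(Y,\ZZ)$.
	This isomorphism preserves Hodge structures, Chern classes, and the hyperplane class.
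	In particular, $\Phi$ is strongly filtered, although $X$ and $Y$ are not birational.
\end{theorem}

\begin{proof}
	The transverse intersections $X_h$ form a smooth projective family over an open subset of $\operatorname{PGL}_{10}(\CC)$.
	This subset is connected and contains $g$ and $g^{-t}$.
	A path joining these two points yields an orientation preserving diffeomorphism between $X$ and $Y$.
	The induced isomorphism of graded rings $\gamma\colon H^\ast(X,\ZZ)\to H^\ast(Y,\ZZ)$ preserves Chern classes and the hyperplane class.

	By Lemma~\ref{lem:lattice}\eqref{lem:lattice2}, the rational extension of $\gamma$ maps $N(X)$ onto $N(Y)$.
	It preserves the Todd class, and so it restricts to an isometry $\psi\colon N(X)\to N(Y)$.
	Choose $\Phi$ with $\Phi^N=\psi$, using Theorem~\ref{thm:filtered}.
	For $x\in N(X)$, we have
	\begin{displaymath}
		\Phi^H\big(x\sqrt{\td(X)}\big)=\psi(x)\sqrt{\td(Y)}=\gamma\big(x\sqrt{\td(X)}\big).
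	\end{displaymath}
	Hence, $\Phi^H$ agrees with $\gamma$ on even cohomology.
	By Lemma~\ref{lem:partner}, it restricts to a Hodge isometry $H^3(X,\ZZ)\to H^3(Y,\ZZ)$.
	So, $\Phi^H$ is a graded isomorphism on integral cohomology, and it preserves Hodge structures, Chern classes, and the hyperplane class.

	It remains to check multiplicativity.
	Products of even classes, as well as the unit, are preserved because $\gamma$ is a ring homomorphism.
	Products of two classes of degree three are preserved because $\Phi^H$ respects the intersection form and the class of a point.
	The product of a class of degree three with an even class of positive degree is zero on both sides.
	The last assertion follows from Lemma~\ref{lem:filtered}.
\end{proof}

\begin{corollary}
	\label{cor:products}
	Let $d\geq3$.
	Suppose $\kappa\in\{0,\dots,d-3\}$, or that $\kappa=-\infty$ and $d\geq4$.
	Then there are nonbirational smooth projective varieties of dimension $d$ and Kodaira dimension $\kappa$, which are related by a strongly filtered equivalence inducing an isomorphism of graded cohomology rings.
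\end{corollary}

\begin{proof}
	Let $\Phi=\Phi_P$ be as in Theorem~\ref{thm:ring}.
	For a smooth projective variety $Z$, the kernel $P\boxtimes\OO_{\Delta_Z}$ defines an equivalence $\Db(X\times Z)\to\Db(Y\times Z)$ \cite[Exercise 5.20]{Huy06}.
	It acts on cohomology by the graded ring isomorphism $\Phi^H\otimes1$, and so it is strongly filtered.

	If $\kappa\geq0$, let $Z$ be a product of $\kappa$ curves of genus two and $d-3-\kappa$ elliptic curves.
	The Albanese maps of $X\times Z$ and $Y\times Z$ have image $Z$, with fibers $X$ and $Y$ respectively.
	A birational map between the products is compatible with their Albanese maps, and would restrict to a birational map between general fibers.
	If $\kappa=-\infty$, let $Z=\PP^{d-3}$.
	As $X$ and $Y$ are not uniruled, they are the bases of the maximal rationally connected fibrations of the two products, and these bases are birational invariants.
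	In either case, $X\times Z$ and $Y\times Z$ have Kodaira dimension $\kappa$ and are not birational.
\end{proof}

\section{Specialization}
\label{sec:specialization}

We use the following part of \cite[Theorem 6.11]{GLMP25}.
Let $Y_1$ and $Y_2$ be proper and flat over a separated Noetherian scheme $B$, and let $K\in\Db(Y_1\times_BY_2)$ be relatively perfect over both factors.
If $\Phi_K$ is an equivalence on $\Db$, then so is its base change along any morphism to $B$ from the spectrum of a field.
The hypothesis on $K$ holds whenever $K$ is perfect.

\begin{proposition}
	\label{prop:specialization}
	Let $X$ and $Y$ be derived equivalent complex Calabi--Yau threefolds.
	There are a finitely generated subring $R\subseteq\CC$ and smooth projective models $\mathcal{X}$ and $\mathcal{Y}$ over $B:=\Spec(R)$ with the following property.
	For every geometric point $s$ of $B$, the fibers $\mathcal{X}_s$ and $\mathcal{Y}_s$ are Calabi--Yau threefolds, and:
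	\begin{enumerate}
		\item \label{prop:specialization1} there is a strongly filtered equivalence $\Db(\mathcal{X}_s)\to\Db(\mathcal{Y}_s)$
		\item \label{prop:specialization2} $\Aut\Db(\mathcal{X}_s)\to\Sp(N(\mathcal{X}_s))$ is surjective.
	\end{enumerate}
	The conclusion remains true if $R$ is replaced by any larger finitely generated subring of $\CC$ which is smooth over $\ZZ$.
\end{proposition}

\begin{proof}
	By Theorem~\ref{thm:filtered}, there is a strongly filtered equivalence $\Phi_P\colon\Db(X)\to\Db(Y)$.
	The group $\Sp(N(X))$ is finitely generated.
	By Theorem~\ref{thm:surjective}, we may choose autoequivalences $\Phi_{Q_1},\dots,\Phi_{Q_m}$ of $\Db(X)$ whose actions generate it.
	Choose also objects $E_1,\dots,E_r\in\Db(X)$ whose classes form a basis of $N(X)$.

	All of these complexes are perfect.
	By \cite[Proposition 3.20]{TT90}, they descend to perfect complexes on smooth projective models over some finitely generated subring $R\subseteq\CC$.
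	The same holds for the kernels of the inverse equivalences, and for the isomorphisms identifying the relevant convolutions with structure sheaves of diagonals.
	We keep the same letters for the descended objects.
	After enlarging $R$, we may assume that it is smooth over $\ZZ[1/7!]$ and that the relative canonical bundles are trivial.
	We may also assume that the relative Hodge and de Rham cohomology sheaves of $\mathcal{X}$, $\mathcal{Y}$, and $\mathcal{X}\times_B\mathcal{Y}$ are locally free and commute with base change.
	The geometric fibers are then Calabi--Yau threefolds.
	The kernels $P$ and $Q_j$ define equivalences over $B$, and hence on every geometric fiber by the result quoted above.
	These conditions are stable under the enlargements of $R$ allowed in the statement.

	We check \eqref{prop:specialization1}.
	Let $j<3$.
	In Hodge or de Rham cohomology, $\ch_j(P)$ is a section of a locally free sheaf on the integral scheme $B$.
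	It vanishes at the generic point, and so it vanishes.
	In $\ell$-adic cohomology, it is a section of a lisse sheaf on the connected scheme $\Spec(R[1/\ell])$, and the same conclusion holds.
	If $s$ is defined over a field $k$ of positive characteristic, then it lifts to the Witt vectors $W(k)$ because $R$ is smooth over $\ZZ$.
	The comparison with the de Rham cohomology of this lift gives the vanishing in crystalline cohomology.
	Thus, $\Phi_{P_s}$ is strongly filtered.

	We check \eqref{prop:specialization2}.
	Euler characteristics of perfect complexes are constant in proper flat families over a connected base.
	So, the matrix $(\chi(E_{a,s},E_{b,s}))_{a,b}$ does not depend on $s$, and the $E_{a,s}$ span a unimodular sublattice $N'\subseteq N(\mathcal{X}_s)$ of rank $r$.
	The even $\ell$-adic cohomology of $\mathcal{X}_s$ has dimension $r$ by smooth proper base change.
	By Riemann--Roch, any Gram matrix of elements of $N(\mathcal{X}_s)$ therefore has rank at most $r$.
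	Since $N'$ is an orthogonal summand and $\chi$ is nondegenerate, this forces $N'=N(\mathcal{X}_s)$.
	The matrix of $\Phi_{Q_{j,s}}$ in this basis is determined by the numbers $\chi(E_{a,s},\Phi_{Q_{j,s}}(E_{b,s}))$, which again do not depend on $s$.
	Hence, these matrices generate $\Sp(N(\mathcal{X}_s))$.
\end{proof}

\begin{corollary}
	\label{cor:fields}
	There is an integer $p_0$ such that, over every algebraically closed field $k$ of characteristic zero or greater than $p_0$, there are nonbirational Calabi--Yau threefolds related by a strongly filtered equivalence.
\end{corollary}

\begin{proof}
	Let $X$ and $Y$ be general dual linear sections, of dimension three, of $\Gr(2,7)$ and of the Pfaffian variety.
	By \cite{BC09}, they are derived equivalent complex Calabi--Yau threefolds with $b_2=1$, and their hyperplane classes satisfy $H_X^3=42$ and $H_Y^3=14$.
	Choose models as in Proposition~\ref{prop:specialization}, over which $H_X$ and $H_Y$ extend to relatively ample line bundles.
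	The image of $B\to\Spec(\ZZ)$ contains the generic point and all but finitely many primes.
	So, for a suitable $p_0$, every field $k$ as in the statement admits a morphism $s\colon\Spec(k)\to B$.
	It suffices to show that $\mathcal{X}_s$ and $\mathcal{Y}_s$ are not birational.

	Suppose they are, and let $W$ be the normalization of the graph of a birational map.
	Regular forms of top degree are birational invariants of smooth proper varieties.
	Hence, the volume forms of $\mathcal{X}_s$ and $\mathcal{Y}_s$ have proportional pullbacks to $W$.
	Each pullback vanishes precisely along the exceptional divisors of the corresponding projection, since the target is smooth.
	The two projections thus have the same exceptional divisors, and the birational map is an isomorphism in codimension one.

	Let $L$ be the line bundle on $\mathcal{Y}_s$ corresponding to $H_X$.
	Then $h^0(L^{\otimes n})=h^0(\OO_{\mathcal{X}_s}(nH_X))$ for all $n$.
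	As $b_2(\mathcal{Y}_s)=1$, the bundle $L$ is numerically equivalent to $aH_Y$ for some $a\in\QQ$, and $a>0$ because $L$ is big.
	So, $L$ is ample, and comparing the growth of sections gives $42=14a^3$.
	This is impossible, since $3$ is not the cube of a rational number.
\end{proof}

\end{document}
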